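\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Div}{\mathrm{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{One-sided stable minimal hypersurfaces: the periodic Bernstein
theorem in all dimensions, and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a periodic, properly immersed, stable minimal hypersurface of
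$\R^{n+1}$ is a hyperplane, for every $n$ and with no assumption of
two-sidedness. For $n=2$ this is due to Ros. More generally, a complete stable
minimal hypersurface with bounded curvature and uniformly bounded area in unit
balls contains arbitrarily large, almost flat regions. The proofs combine index
theory with a coercivity inequality for the tangential Dirac operator, which we
derive from stability. The same inequality shows that a Ricci-flat K3 surface
contains no closed, immersed, stable minimal hypersurface.
\end{abstract}

\section{Introduction.}

This paper concerns the stable Bernstein problem for minimal hypersurfaces that
need not have a global unit normal. A minimal immersion is {\it stable} if the
second variation of area is non-negative for all compactly supported sections of
its normal bundle. It is {\it two-sided} if this bundle is trivial, and
{\it one-sided} otherwise. Complete, two-sided, stable minimal surfaces in $\R^3$
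are planes, by work of do Carmo and Peng~\cite{cp}, Fischer-Colbrie and
Schoen~\cite{fcs} and Pogorelov~\cite{po}. The same is now known for
hypersurfaces of $\R^{n+1}$ with $n\leq 6$; see Chodosh and Li~\cite{cl} for
$n=3$, and the introduction of~\cite{lw} for the other dimensions. Ros~\cite{ros}
removed the hypothesis of two-sidedness when $n=2$. Whether it can be removed in
higher dimensions is an open problem.

Periodic hypersurfaces are a natural place to look for counterexamples, because
flat tori of every dimension at least three can contain closed, one-sided, stable
minimal hypersurfaces that are not totally geodesic (Remark~\ref{remsharp}). We
settle the periodic case in all dimensions. Call an immersion
$x\colon M\to\R^{n+1}$ {\it periodic} if there is a compact subset of $M$ into
which every point can be moved by an isometry $\sigma$ of $M$ such that
$x\circ\sigma=g\circ x$ for some rigid motion $g$. Throughout, manifolds are
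connected and have no boundary, and $\dim M=n\geq 2$.

\begin{theorem}
\label{thmperiodic}
Every proper, periodic, stable minimal immersion $x\colon M\to\R^{n+1}$,
one-sided or two-sided, parameterizes a hyperplane.
\end{theorem}

Consequently, a closed minimal hypersurface of a closed flat manifold is either
totally geodesic or becomes unstable in a finite cover
(Corollary~\ref{corcover}). For oriented surfaces of higher codimension,
stability in all finite covers has been studied by Fraser and Schoen~\cite{fs}
and by Li and Wang~\cite{lw}. In Ricci-flat K3 surfaces, and more generally in
non-flat hyperk\"ahler four-manifolds, no cover is needed:

\begin{theorem}
\label{thmk3}
If a hyperk\"ahler four-manifold, not necessarily complete, contains a closed,
immersed, stable minimal hypersurface, then the four-manifold is flat.
\end{theorem}

For closed geodesics in such manifolds, Bourguignon and Yau~\cite{by} showed that
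stability forces the ambient curvature to vanish along the geodesic. For
surfaces, see Micallef and Wolfson~\cite{mw}.

In the two-sided case, Theorem~\ref{thmperiodic} follows by multiplying the unit
normal by a cutoff function. No such test field exists on a one-sided
hypersurface. Ros used harmonic one-forms instead. His method has extensions to
higher dimensions~\cite{acs,li}, but their lower bounds for the index require a
large first Betti number or many ends, and for $n\geq 3$ there is no Gauss--Bonnet
argument to supply these.

Next we fix notation for a more general statement, from which
Theorem~\ref{thmperiodic} will follow. We write $\B(y,r)$ for open Euclidean
balls, $d_M$ and $B_M(p,r)$ for the intrinsic distance and balls of $M$, and $A$
for its second fundamental form.

\begin{theorem}[Existence of almost flat regions]
\label{thmflat}
Given $n\geq 2$ and $\Lambda,\ve>0$, there exists $R>0$ with the following
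property. Let $x\colon M\to\R^{n+1}$ be a complete, stable minimal immersion with
\begin{equation}
\label{bounds}
|A|\leq\Lambda,\qquad
\mathrm{Area}\big(x^{-1}(\B(y,1))\big)\leq\Lambda\quad\mbox{for all }y\in\R^{n+1}.
\end{equation}
Then every intrinsic ball of radius $R$ contains a point $q$ such that $|A|<\ve$
on $\overline{B}_M(q,1/\ve)$.
\end{theorem}

For $n\geq 7$ one cannot conclude that $M$ is flat, as shown by the smooth
minimizers asymptotic to the Simons cone~\cite{bdg}. For $3\leq n\leq 6$, our
results do not settle the one-sided Bernstein problem for general complete
hypersurfaces.

The main step in the proof of Theorem~\ref{thmflat} is to exclude hypersurfaces
that fill space. We say that $x\colon M\to\R^{n+1}$ is a {\it quasi-isometry} if
there are $b,K,L>0$ such that $x(M)$ meets every open ball of radius $b$ and
\begin{equation}
\label{qi}
d_M(p,q)\leq K|x(p)-x(q)|+L\qquad\mbox{for all }p,q\in M.
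\end{equation}

\begin{theorem}[Instability of space-filling hypersurfaces]
\label{thmqi}
A complete minimal immersion $x\colon M\to\R^{n+1}$ that has bounded second
fundamental form and is a quasi-isometry is unstable.
\end{theorem}

The proof compares two indices. On $M$ we consider a Dirac operator with a linear
potential. Its index is zero, essentially because $x$ is not surjective. Under
rescaling, $M$ converges to $\R^{n+1}$ and the operator converges formally to a
harmonic oscillator with non-zero index. Stability makes this convergence strong
enough to preserve the index, which is a contradiction.

Several of our tools are classical. Summing the second variation over a family of
ambient vector fields is the method of Lawson and Simons~\cite{ls}. The
tangential Dirac operator and the oscillator both appear in work of
Witten~\cite{w1,w2}; see also~\cite{hkt} for the latter. The index obstruction is
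an analogue of the fermion doubling theorem of Nielsen and Ninomiya~\cite{nn}.
Stryker~\cite{st} has used Dirac operators in a different way to reprove the
two-sided theorem in $\R^3$.

The sections are arranged as follows. Section~\ref{secdirac} contains the
coercivity inequality and the computation of the index on $M$. We prove
Theorem~\ref{thmqi} in Section~\ref{secqi}, and deduce Theorem~\ref{thmflat} in
Section~\ref{secflat} and Theorem~\ref{thmperiodic} in Section~\ref{secperiodic}.
Theorem~\ref{thmk3}, which depends only on Lemma~\ref{lemstab}, is proved in
Section~\ref{seck3}.

\section{Stable minimal hypersurfaces and the tangential Dirac operator.}
\label{secdirac}

Let $M$ be a minimal hypersurface immersed in a Riemannian manifold $N$ with
curvature tensor $\Rm$, and let $e_1,\dots,e_n$ be a local orthonormal frame of
$M$. If $X$ is a compactly supported section of $TN|_M$, then
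$\int_M\Div_MX=0$, where $\Div_MX=\sum_k\langle\nabla_{e_k}X,e_k\rangle$. The
second derivative of area along the variation $\exp(sX)$ is
\begin{equation}
\label{second}
\begin{split}
Q(X)=\int_M\Big(&\sum_k|(\nabla_{e_k}X)^\perp|^2+(\Div_MX)^2\\
&-\sum_{k,l}\langle\nabla_{e_k}X,e_l\rangle\langle\nabla_{e_l}X,e_k\rangle
-\sum_k\langle\Rm(X,e_k)e_k,X\rangle\Big);
\end{split}
\end{equation}
see~\cite{ls} and~\cite[\S 9]{si}. Since $M$ is minimal, $Q(X)=Q(X^\perp)$. Thus
stability means that $Q(X)\geq 0$ for all such $X$, a condition that does not
involve a unit normal.

\begin{definition}
Let $E\to N$ be a Euclidean vector bundle with a metric connection and let $W$ be
a Euclidean vector space. A {\it parallel multiplication} is a parallel section
$\gamma$ of $T^*N\otimes\mathrm{Hom}(E,W)$ such that
$|\gamma(v)\psi|=|v||\psi|$. Its {\it tangential Dirac operator} sends a section
$\psi$ of $E|_M$ to the $W$-valued function
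\[
D\psi=\sum_{k=1}^n\gamma(e_k)\nabla_{e_k}\psi .
\]
\end{definition}

\begin{lemma}[Coercivity Lemma]
\label{lemstab}
Let $N$ be Ricci-flat with a parallel multiplication, let $M$ be a minimal
hypersurface immersed in $N$, and let $\psi$ be a smooth, compactly supported
section of $E|_M$. Then $\int_MD\psi=0$. If $M$ is stable, then
\begin{equation}
\label{korn}
\int_M|\nabla\psi|^2\leq 2\int_M|D\psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take an orthonormal basis $\{w_\alpha\}$ of $W$ and define sections $X_\alpha$ of
$TN|_M$ by $\langle X_\alpha,v\rangle=\langle\gamma(v)\psi,w_\alpha\rangle$.
Write $\psi_k=\nabla_{e_k}\psi$. As $\gamma$ is parallel,
\[
\langle\nabla_{e_k}X_\alpha,v\rangle=\langle\gamma(v)\psi_k,w_\alpha\rangle .
\]
In particular $\Div_MX_\alpha=\langle D\psi,w_\alpha\rangle$, which gives the
first statement.

Now sum the integrand of (\ref{second}) over the fields $X_\alpha$. The first
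term gives $\sum_k|\gamma(\nu)\psi_k|^2=|\nabla\psi|^2$, where $\nu$ is a local
unit normal, and the second gives $|D\psi|^2$. Polarizing
$|\gamma(v)\psi|=|v||\psi|$ in both variables, we get
\[
\langle\gamma(e_l)\psi_k,\gamma(e_k)\psi_l\rangle
+\langle\gamma(e_k)\psi_k,\gamma(e_l)\psi_l\rangle
=2\delta_{kl}\langle\psi_k,\psi_l\rangle .
\]
Hence the third term gives
\[
-\sum_{k,l}\langle\gamma(e_l)\psi_k,\gamma(e_k)\psi_l\rangle
=|D\psi|^2-2|\nabla\psi|^2 .
\]
Finally, $\sum_\alpha\langle X_\alpha,v\rangle^2=|\psi|^2|v|^2$ for all $v$, so
the last term gives $-|\psi|^2\sum_k\mathrm{Ric}(e_k,e_k)=0$. Therefore
\[
\sum_\alpha Q(X_\alpha)=\int_M\big(2|D\psi|^2-|\nabla\psi|^2\big),
\]
and (\ref{korn}) follows.
\end{proof}

Until Section~\ref{seck3} we take $N=\R^{n+1}$ and
$W=\bigwedge^*\R^{n+1}=W^+\oplus W^-$, split into forms of even and odd degree.
The bundle $E$ is trivial with fiber $W$, and we put
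\[
\gamma(v)\psi=v\wedge\psi-\iota_v\psi,\qquad
\beta(v)\psi=v\wedge\psi+\iota_v\psi .
\]
Both maps exchange $W^+$ and $W^-$. The first is skew-symmetric, the second is
symmetric, and
\[
\gamma(v)^2=-|v|^2,\qquad\beta(v)^2=|v|^2,\qquad
\gamma(v)\beta(w)=-\beta(w)\gamma(v).
\]
The operator $D$ is elliptic. It is formally self-adjoint on a minimal
hypersurface, because
$\langle D\psi,\phi\rangle-\langle\psi,D\phi\rangle=\Div_MY$ for the field $Y$
given by $\langle Y,v\rangle=\langle\gamma(v)\psi,\phi\rangle$.

Let $x\colon M\to\R^{n+1}$ be a proper, stable minimal immersion. Denote by
$\|\cdot\|$ the $L^2$ norm, and by $\cH=\cH^+\oplus\cH^-$ the Hilbert space of
functions $\psi\in H^1_{\rm loc}(M,W)$ with
\[
\|\psi\|_{\cH}^2=\|\nabla\psi\|^2+\|\psi\|^2+\big\||x|\psi\big\|^2<\infty .
\]
Since $x$ is proper, $C_c^\infty(M,W)$ is dense in $\cH$ and the inclusion
$\cH\subset L^2$ is compact. For $t>0$ and $y\in\R^{n+1}$, consider the formally
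self-adjoint operator
\[
T_{t,y}=D+t\beta(x-y).
\]
The anticommutation relation above gives
\[
T_{t,y}^2=D^2+t^2|x-y|^2+t\sum_k\gamma(e_k)\beta(e_k),
\]
and the last sum has norm at most $n$. By (\ref{korn}) and density,
\begin{equation}
\label{apriori}
\tfrac12\|\nabla\psi\|^2+t^2\big\||x-y|\psi\big\|^2
\leq\|T_{t,y}\psi\|^2+nt\|\psi\|^2\qquad\mbox{for all }\psi\in\cH .
\end{equation}

\begin{proposition}
\label{propindex}
For a proper, stable minimal immersion, $T_{1,0}\colon\cH^-\to L^2(M,W^+)$ is a
Fredholm operator of index zero.
\end{proposition}

\begin{proof}
By (\ref{apriori}) and the compactness of $\cH\subset L^2$, each operator
$T_{t,y}\colon\cH^-\to L^2(M,W^+)$ has finite-dimensional kernel and closed
range. These operators depend continuously on $(t,y)$ in the operator norm, so
they all have the same index in $\Z\cup\{-\infty\}$;
see~\cite[Chapter IV, \S 5]{ka}. It suffices to find one that is invertible.

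The set $x(M)$ is closed and has measure zero. Choose $y$ at distance $\delta>0$
from it and choose $t>n/\delta^2$. Then (\ref{apriori}) gives
\begin{equation}
\label{invert}
(t^2\delta^2-nt)\|\psi\|^2\leq\|T_{t,y}\psi\|^2\qquad\mbox{for all }\psi\in\cH ,
\end{equation}
so $T_{t,y}$ is injective. If $\phi\in L^2(M,W^+)$ is orthogonal to
$T_{t,y}(\cH^-)$, then $\phi$ is a weak, hence smooth, solution of
$T_{t,y}\phi=0$. Take compactly supported cutoff functions $\eta_i\nearrow1$ with
$\sup|\nabla\eta_i|\to0$. Then
$T_{t,y}(\eta_i\phi)=\gamma(\nabla\eta_i)\phi$ tends to zero in $L^2$, and
(\ref{invert}) implies $\phi=0$. Thus $T_{t,y}$ is also surjective.
\end{proof}

\section{Proof of Theorem~\ref{thmqi}.}
\label{secqi}

Suppose that $x\colon M\to\R^{n+1}$ is a complete, stable minimal immersion with
$|A|\leq\Lambda$ which is a quasi-isometry. By (\ref{qi}), $x$ is proper. In this
section $c$ and $C$ denote positive constants that may change from line to line
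and never depend on the index $j$ of a sequence.

We will use two standard facts about the intrinsic balls of $M$ of any fixed
radius. Their areas are bounded above and below by positive constants, by the
Bishop inequality and the uniform graph lemma. They also satisfy the Neumann
Poincar\'e inequality in $L^2$ with a uniform constant, because
$\mathrm{Ric}_M\geq-\Lambda^2$; see Buser~\cite{bu}.

Let $P(p)$ be the matrix of the orthogonal projection of $\R^{n+1}$ onto the
tangent space of $M$ at $p$. Note that $\mathrm{tr}\,P=n$.

\begin{assertion}
\label{asscube}
There exists $\ell>0$ such that every cube $\cC\subset\R^{n+1}$ of side $\ell$
satisfies
\[
c\,\mathrm{Id}\leq\int_{x^{-1}(\cC)}P\leq C\,\mathrm{Id}.
\]
\end{assertion}

\begin{proof}
For any fixed $\ell$, (\ref{qi}) shows that $x^{-1}(\cC)$ lies in an intrinsic
ball of bounded radius, which gives the upper bound. Let $y$ be the center of
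$\cC$ and let $e$ be a unit vector. Choose $p,q$ with $x(p)\in\B(y,b)$ and
$x(q)\in\B(x(p)+2be,b)$. Then
\[
\langle x(q)-x(p),e\rangle>b,\qquad d_M(p,q)\leq\rho:=3bK+L.
\]
The gradient of $\langle x,e\rangle$ is $Pe$, so $|Pe|\geq b/\rho$ at some point
of a minimizing geodesic from $p$ to $q$. The function $|Pe|$ is
$\Lambda$-Lipschitz. Hence $|Pe|\geq b/(2\rho)$ on the intrinsic ball of radius
$\min\{1,b/(2\rho\Lambda)\}$ about that point. For $\ell=2(b+\rho+1)$ this ball
lies in $x^{-1}(\cC)$, and the lower bound follows.
\end{proof}

\begin{assertion}
\label{asslimit}
There exist $y_j\in\R^{n+1}$, $r_j\to\infty$, $\theta>0$ and a positive definite
symmetric matrix $a$ such that the immersions and measures
\[
x_j=(x-y_j)/r_j,\qquad\mu_j=\theta\,r_j^{-(n+1)}\,d\mathrm{Area}_M
\]
satisfy, for all $f\in C_c(\R^{n+1})$,
\begin{equation}
\label{weak}
\int_Mf(x_j)\,d\mu_j\to\int_{\R^{n+1}}f,\qquad
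\int_Mf(x_j)P\,d\mu_j\to a\int_{\R^{n+1}}f .
\end{equation}
\end{assertion}

\begin{proof}
Let $m_{y,r}$ be the push-forward under $(x-y)/r$ of the matrix-valued measure
$r^{-(n+1)}P\,d\mathrm{Area}_M$. By Assertion~\ref{asscube}, these measures are
uniformly locally bounded for $r\geq1$. Moreover, for some $s_i\to\infty$ the
measures $m_{0,s_i}$ converge weakly to $\widehat a(z)\,dz$, where $\widehat a$
is measurable and $c\,\mathrm{Id}\leq\widehat a\leq C\,\mathrm{Id}$.

Let $z_0$ be a Lebesgue point of $\widehat a$. For fixed $\tau>0$, the measures
$m_{s_iz_0,s_i\tau}$ converge to $\widehat a(z_0+\tau z)\,dz$, which converges to
$\widehat a(z_0)\,dz$ as $\tau\to0$. A diagonal argument gives $y_j$ and
$r_j\to\infty$ with $m_{y_j,r_j}\to\widehat a(z_0)\,dz$. Put
$\theta=n/\mathrm{tr}\,\widehat a(z_0)$ and $a=\theta\,\widehat a(z_0)$. This
proves the second limit in (\ref{weak}), and the first follows by taking traces.
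\end{proof}

Choose an orthonormal basis $v_1,\dots,v_{n+1}$ of eigenvectors of $a$, with
eigenvalues $a_i>0$ and associated coordinates $z_i$. On $\R^{n+1}$ define
\[
T_\infty=\sum_ia_i\gamma(v_i)\partial_i+\beta(z),\qquad
G(z)=\exp\Big(-\sum_i\frac{z_i^2}{2a_i}\Big).
\]
We regard $G$ as a form of degree zero, so it takes values in $W^+$. A direct
computation gives $T_\infty G=0$.

\begin{assertion}
\label{assosc}
Every distributional solution $\psi\in L^2(\R^{n+1},W)$ of $T_\infty\psi=0$ is a
multiple of $G$.
\end{assertion}

\begin{proof}
We have
\[
T_\infty^2=\sum_i\big(-a_i^2\partial_i^2+z_i^2+a_i\gamma(v_i)\beta(v_i)\big).
\]
On a monomial $v_{i_1}\wedge\dots\wedge v_{i_p}$, the map
$\gamma(v_i)\beta(v_i)$ is multiplication by $2m_i-1$, where $m_i=1$ if $v_i$
occurs in the monomial and $m_i=0$ otherwise. Products of rescaled Hermite
functions and monomials therefore form an orthonormal basis of $L^2$ consisting
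of Schwartz eigenfunctions of $T_\infty^2$. The eigenvalues are
$\sum_i2a_i(k_i+m_i)$, with $k_i\geq0$ integers. The solution $\psi$ is
orthogonal to every eigenfunction with non-zero eigenvalue, and the only
remaining one is a multiple of $G$.
\end{proof}

Let $M_j$ be $M$ with the metric induced by the proper, stable minimal immersion
$x_j$. Let $\cH_j$ and $T_j$ be the corresponding space $\cH$ and operator
$T_{1,0}$. We compute norms and inner products on $M_j$ with respect to $\mu_j$,
and write $\|\cdot\|_j$ and $\langle\cdot,\cdot\rangle_j$ for those of $L^2$. As
$\mu_j$ is a constant multiple of the Riemannian measure of $M_j$, inequality
(\ref{apriori}) holds for these norms. Thus
\begin{equation}
\label{apriorij}
\|\psi\|_{\cH_j}\leq C\big(\|T_j\psi\|_j+\|\psi\|_j\big).
\end{equation}

\begin{assertion}
\label{asscompact}
Let $\psi_j\in\cH_j^-$ satisfy $\|\psi_j\|_{\cH_j}\leq C$ along a sequence of
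indices $j\to\infty$. After passing to a subsequence, there exists
$\psi\in L^2(\R^{n+1},W^-)$ such that $\|\psi_j\|_j\to\|\psi\|$ and
\[
\langle T_j\psi_j,\phi\circ x_j\rangle_j\to\langle\psi,T_\infty\phi\rangle
\qquad\mbox{for all }\phi\in C_c^\infty(\R^{n+1},W).
\]
\end{assertion}

\begin{proof}
Tile $\R^{n+1}$ by a grid of half-open coordinate cubes of side $h_j=\ell/r_j$.
For such a cube $\cC$, put $\cC^*=x_j^{-1}(\cC)$. By Assertion~\ref{asscube},
\[
c\,h_j^{n+1}\leq\mu_j(\cC^*)\leq C\,h_j^{n+1}.
\]
Let $u_j\colon\R^{n+1}\to W^-$ be the step function whose value $u_j(\cC)$ on
$\cC$ is the mean of $\psi_j$ over $\cC^*$. By Jensen's inequality,
$\int(1+|z|^2)|u_j|^2\leq C$.

By (\ref{qi}), the preimages of $\cC$ and of all adjacent cubes lie in a ball
$B_{\cC}$ of $M_j$ of radius $Ch_j$ centered at a point of $\cC^*$. These balls
have uniformly bounded overlap, since $x_j$ is $1$-Lipschitz on $M_j$. They are
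balls of a fixed radius in $M$, so they satisfy the Poincar\'e inequality on
$M_j$ with constant $Ch_j^2$. Compare $\psi_j$ with its mean over $B_{\cC}$ and
sum over $\cC$. This gives
\begin{equation}
\label{steps}
\|\psi_j-u_j\circ x_j\|_j^2
+\sum_{\cC,\cC'\ \mathrm{adjacent}}h_j^{n+1}|u_j(\cC)-u_j(\cC')|^2
\leq Ch_j^2\|\nabla\psi_j\|_j^2\leq Ch_j^2 .
\end{equation}
In particular, translating $u_j$ by at most $h_j$ along a coordinate axis changes
it by at most $Ch_j$ in $L^2$. By the triangle inequality,
\[
\|u_j(\cdot+w)-u_j\|\leq C(|w|+h_j)\qquad\mbox{for all }w\in\R^{n+1}.
\]
Since $h_j\to0$, the Kolmogorov--Riesz theorem gives a subsequence of the $u_j$
that converges in $L^2$ to some $\psi$.

Let $\omega_j$ and $P_j$ be the step functions whose values on $\cC$ are
$h_j^{-(n+1)}\mu_j(\cC^*)$ and $h_j^{-(n+1)}\int_{\cC^*}P\,d\mu_j$, respectively.
They are uniformly bounded, and by (\ref{weak}) they converge to $1$ and $a$ in
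the weak-$*$ topology of $L^\infty$. As $|u_j|^2\to|\psi|^2$ in $L^1$, we obtain
from (\ref{steps}) that
\[
\|\psi_j\|_j^2=\int|u_j|^2\omega_j+o(1)\to\|\psi\|^2 .
\]
Similarly, for $f\in C_c(\R^{n+1},W)$, (\ref{steps}) and the uniform continuity
of $f$ give
\begin{equation}
\label{product}
\int_M\langle\psi_j,f(x_j)\rangle P\,d\mu_j
=\int\langle u_j,f\rangle P_j+o(1)\to a\int\langle\psi,f\rangle .
\end{equation}
Finally, $\phi\circ x_j$ has compact support, so
$\langle T_j\psi_j,\phi\circ x_j\rangle_j
=\langle\psi_j,T_j(\phi\circ x_j)\rangle_j$. By the chain rule,
\[
T_j(\phi\circ x_j)=\sum_{i,l}\langle Pv_i,v_l\rangle\,
\gamma(v_l)(\partial_i\phi)(x_j)+\beta(x_j)\phi(x_j).
\]
The last statement of the assertion now follows from (\ref{product}) and its
trace.
\end{proof}

\begin{assertion}
\label{assgap}
For all large $j$, we have $\|\psi\|_{\cH_j}\leq C\|T_j\psi\|_j$ for every
$\psi\in\cH_j^-$.
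\end{assertion}

\begin{proof}
Otherwise, by (\ref{apriorij}), along a subsequence there are
$\psi_j\in\cH_j^-$ with $\|\psi_j\|_j=1$, $\|T_j\psi_j\|_j\to0$ and
$\|\psi_j\|_{\cH_j}\leq C$. Assertion~\ref{asscompact} then produces a
$W^-$-valued solution of $T_\infty\psi=0$ with $\|\psi\|=1$. This contradicts
Assertion~\ref{assosc}, since $G$ takes values in $W^+$.
\end{proof}

We can now complete the proof. For large $j$, the operator
$T_j\colon\cH_j^-\to L^2(M_j,W^+)$ is injective by Assertion~\ref{assgap}, and
hence surjective by Proposition~\ref{propindex}. Fix a non-negative, non-zero
function $f\in C_c^\infty(\R^{n+1})$, regarded as a form of degree zero, and
solve
\[
T_j\psi_j=f\circ x_j,\qquad\psi_j\in\cH_j^- .
\]
The norms $\|f\circ x_j\|_j$ are bounded by (\ref{weak}), so
$\|\psi_j\|_{\cH_j}\leq C$ by Assertion~\ref{assgap}.
Assertion~\ref{asscompact} and (\ref{weak}) give $\psi\in L^2$ such that
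\[
\langle\psi,T_\infty\phi\rangle=\langle f,\phi\rangle
\]
for all $\phi\in C_c^\infty(\R^{n+1},W)$, and by density for all Schwartz
functions $\phi$. Taking $\phi=G$ yields $0=\int fG>0$. This contradiction proves
Theorem~\ref{thmqi}. \qed

\section{Proof of Theorem~\ref{thmflat}.}
\label{secflat}

We will reduce the theorem to Theorem~\ref{thmqi} by passing to an extremal limit
of translates. Meeks, P\'erez and Ros~\cite{mpr} use this technique, maximizing
the mean curvature of a leaf, in their curvature estimate for foliations by
surfaces of constant mean curvature. The quantity maximized here is a number of
sheets.

Fix $n,\Lambda,\ve$. Let $x_j\colon M_j\to\R^{n+1}$ be complete, stable minimal
immersions satisfying (\ref{bounds}), and let $p_j\in M_j$ with $x_j(p_j)=0$. By
the uniform graph lemma and elliptic estimates, a subsequence has a
{\it pointed limit}. This is a complete minimal immersion
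$x\colon M\to\R^{n+1}$ with a point $p$, an exhaustion of $M$ by open sets $U_j$,
and embeddings $F_j\colon U_j\to M_j$ such that $F_j(p)=p_j$ and
$x_j\circ F_j\to x$ smoothly on compact sets. Intrinsic distances converge under
the $F_j$, and for each $r$ the ball $B_{M_j}(p_j,r)$ lies in
$F_j(B_M(p,r+1))$ for large $j$. The limit satisfies (\ref{bounds}). It is
stable, as one sees by transplanting a compactly supported $\R^{n+1}$-valued
field to $M_j$ and passing to the limit in (\ref{second}).

Let $\cM$ be the class of complete, stable minimal immersions satisfying
(\ref{bounds}) for which every closed intrinsic ball of radius $1/\ve$ contains a
point with $|A|\geq\ve$. This class is closed under translations and pointed
limits. If the theorem fails for every $R$, then a pointed limit at the centers
of the offending balls belongs to $\cM$. We therefore assume that
$\cM\neq\emptyset$ and seek a contradiction.

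\begin{assertion}
\label{asswalk}
There exist $b,K>0$ such that for all $M\in\cM$, $p\in M$ and $y\in\R^{n+1}$,
some $q\in M$ satisfies $x(q)\in\B(y,b)$ and $d_M(p,q)\leq K|x(p)-y|$.
\end{assertion}

\begin{proof}
We claim that there is a positive integer $k$ such that for all $M\in\cM$,
$p\in M$ and unit vectors $e$, some point $p'$ satisfies
\[
d_M(p,p')\leq k,\qquad\langle x(p')-x(p),e\rangle\geq 1/k .
\]
Otherwise, a pointed limit of counterexamples is a member of $\cM$ on which a
non-zero linear function attains its maximum. Linear functions are harmonic on a
minimal hypersurface, so this limit lies in a hyperplane, contrary to the
definition of $\cM$.

If $s=|x(p)-y|\geq k^3$, apply the claim with $e=(y-x(p))/s$. Then
\[
|x(p')-y|^2\leq s^2-\frac{2s}{k}+k^2\leq s^2-\frac sk
\leq\Big(s-\frac1{2k}\Big)^2 .
\]
After at most $2ks$ such steps we reach $\B(y,k^3)$. The assertion holds with
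$b=k^3$ and $K=2k^2$.
\end{proof}

\begin{assertion}
\label{assextremal}
There exist $M\in\cM$ and $L>0$ such that $x^{-1}(\B(y,b))$ has diameter at most
$L$ with respect to $d_M$, for all $y\in\R^{n+1}$.
\end{assertion}

\begin{proof}
Call a positive integer $m$ {\it admissible} if for every $L>0$ there exist
$M\in\cM$, $y\in\R^{n+1}$ and $m$ points of $x^{-1}(\B(y,b))$ whose mutual
distances in $M$ exceed $L$. The integer $1$ is admissible. For $L\geq2$, the
intrinsic unit balls about such points are disjoint, have areas bounded below and
lie in $x^{-1}(\B(y,b+1))$. By (\ref{bounds}), there is thus a largest admissible
integer $m$. Fix $L$ for which no such configuration of $m+1$ points exists.

Choose $M_j\in\cM$ and points $p_j^1,\dots,p_j^m\in M_j$ whose mutual distances
exceed $j$ and whose images lie in a ball of radius $b$. Translate so that
$x_j(p_j^1)=0$; then $|x_j(p_j^i)|<2b$ for all $i$. Let $M\in\cM$ be a pointed
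limit of $(M_j,p_j^1)$.

Suppose that $q,q'\in x^{-1}(\B(y,b))$ and $d_M(q,q')>L$. For large $j$, the
points $F_j(q)$ and $F_j(q')$ lie in $x_j^{-1}(\B(y,b))$, are more than $L$
apart, and stay at bounded distance from $p_j^1$. For $2\leq i\leq m$,
Assertion~\ref{asswalk} gives $q_j^i\in x_j^{-1}(\B(y,b))$ within distance
$K(2b+|y|)$ of $p_j^i$. For large $j$, the $m+1$ points
\[
F_j(q),\ F_j(q'),\ q_j^2,\dots,q_j^m
\]
have mutual distances greater than $L$. This contradicts the choice of $L$.
\end{proof}

Let $M$ be given by Assertion~\ref{assextremal}. By Assertion~\ref{asswalk},
$x(M)$ meets every ball of radius $b$. Given $p,p'\in M$, the same assertion with
$y=x(p')$ provides a point $q$, and $d_M(q,p')\leq L$ by
Assertion~\ref{assextremal}. Hence $d_M(p,p')\leq K|x(p)-x(p')|+L$, so $x$ is a
quasi-isometry. This contradicts Theorem~\ref{thmqi} and proves
Theorem~\ref{thmflat}. \qed

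\section{Proof of Theorem~\ref{thmperiodic}.}
\label{secperiodic}

Let $x\colon M\to\R^{n+1}$ be proper, periodic and stable, and let $Z\subset M$
be a compact set as in the definition of periodicity. Then $M$ is complete and
$|A|$ is bounded. If $\B(y,1)$ contains a point $x(p)$, then a symmetry that
moves $p$ into $Z$ moves $x^{-1}(\B(y,1))$ into the preimage of the closed
$2$-neighborhood of $x(Z)$. This preimage is compact, so (\ref{bounds}) holds for
some $\Lambda$.

For each $\ve>0$, Theorem~\ref{thmflat} gives an intrinsic ball of radius $1/\ve$
on which $|A|<\ve$. By periodicity we may assume that its center lies in $Z$.
Letting $\ve\to0$, we conclude that $A=0$, which proves the theorem. \qed

\begin{corollary}
\label{corcover}
Let $\Sigma$ be a closed minimal hypersurface immersed in a closed flat manifold
$N$. If $\Sigma$ is not totally geodesic, then its lift to some finite cover of
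$N$ is unstable.
\end{corollary}

\begin{proof}
By Bieberbach's theorem we may assume that $N=\R^{n+1}/\Gamma$ for a lattice
$\Gamma$. Let $\widehat\Sigma\to\Sigma$ be the pull-back of the covering
$\R^{n+1}\to N$, and let $M$ be a component of $\widehat\Sigma$. Then $M$ is
properly immersed in $\R^{n+1}$, and its stabilizer in $\Gamma$ acts on it with
quotient $\Sigma$. By Theorem~\ref{thmperiodic}, some compactly supported field
$X$ along $M$ has $Q(X)<0$. For large integers $k$, the projection
$\widehat\Sigma\to\widehat\Sigma/k\Gamma$ is injective on a neighborhood of the
support of $X$. Hence $\widehat\Sigma/k\Gamma$ is unstable in
$\R^{n+1}/k\Gamma$.
\end{proof}

\begin{remark}
\label{remsharp}
The cover in Corollary~\ref{corcover} is needed in every dimension.
Ross~\cite{ross} proved that the genus three Schwarz P surface is stable in its
cubic torus for variations that preserve volume. A translation of order two
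exchanges the two sides of this surface, and functions that are odd under this
translation have mean zero. The quotient is therefore a stable, one-sided minimal
surface in a flat three-torus; see also~\cite{ros}. Its product with a flat
$(n-2)$-torus is stable and is not totally geodesic.
\end{remark}

\section{Proof of Theorem~\ref{thmk3}.}
\label{seck3}

Let $N$ be a hyperk\"ahler four-manifold, with parallel orthogonal complex
structures $I_1$, $I_2$ and $I_3=I_1I_2=-I_2I_1$, and put $I_0=\mathrm{Id}$.
Recall that $N$ is Ricci-flat. Let $M$ be a closed, stable minimal hypersurface
immersed in $N$.

\begin{assertion}
\label{assparallel}
The bundle $TN|_M$ has a global parallel frame.
\end{assertion}

\begin{proof}
If $v$ is a unit vector, then $I_0v,\dots,I_3v$ is an orthonormal basis. Hence
\[
\gamma(v)\psi=\big(\langle\psi,I_\alpha v\rangle\big)_{\alpha=0}^3
\]
is a parallel multiplication with $E=TN$ and $W=\R^4$, and $\gamma(v)$ is an
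isomorphism for $v\neq0$. The tangential Dirac operator $D$ is thus an elliptic
differential operator on a closed manifold of odd dimension. Every such operator
has index zero, whether or not the manifold is
orientable~\cite[Proposition 9.2]{as}.

By Lemma~\ref{lemstab}, the image of $D$ is orthogonal to the constant
$\R^4$-valued functions. So the cokernel of $D$, and therefore also its kernel,
has dimension at least four. By (\ref{korn}), every element of the kernel is
parallel. Since $M$ is connected, four linearly independent parallel sections
form a frame.
\end{proof}

\begin{assertion}
\label{assjets}
For every $m\geq0$, the tensor $\nabla^m\Rm$ vanishes along $M$.
\end{assertion}

\begin{proof}
We begin with an algebraic observation. Let $U$ be a vector-valued two-form on
$T_pN$, $p\in M$, which vanishes on $T_pM$ and satisfies
$U(I_\alpha v,I_\alpha w)=U(v,w)$ for all $\alpha,v,w$. Then $U=0$. Indeed, if
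$\nu$ is a unit normal, then $I_1\nu,I_2\nu,I_3\nu$ is a basis of $T_pM$, and
\[
U(\nu,I_1\nu)=U(I_2\nu,I_2I_1\nu)=-U(I_2\nu,I_3\nu)=0 .
\]
The components $U(\nu,I_2\nu)$ and $U(\nu,I_3\nu)$ vanish in the same way.

The curvature form $\Rm$ is invariant under each $I_\alpha$, because the metric
is K\"ahler for each complex structure. It vanishes on $TM$ by
Assertion~\ref{assparallel}. This proves the case $m=0$.

Let $m\geq1$ and suppose that all derivatives of $\Rm$ of order less than $m$
vanish along $M$. Then $\nabla^m_{w_1,\dots,w_m}\Rm=0$ along $M$ whenever $w_1$
is tangent. By the Ricci identities and the inductive hypothesis, this expression
is symmetric in $w_1,\dots,w_m$ along $M$. It remains to consider
$U=\nabla^m_{\nu,\dots,\nu}\Rm$. For tangent vectors $v,w$, the second Bianchi
identity, differentiated $m-1$ times, gives
\[
U(v,w)=-(\nabla^m_{\nu,\dots,\nu,v}\Rm)(w,\nu)
-(\nabla^m_{\nu,\dots,\nu,w}\Rm)(\nu,v)=0 .
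\]
As the $I_\alpha$ are parallel, $U$ is invariant under them. The observation
above gives $U=0$.
\end{proof}

Ricci-flat metrics are real analytic in harmonic coordinates~\cite{dk}. Since $N$
is connected, Assertion~\ref{assjets} implies that $\Rm=0$ on $N$. This proves
Theorem~\ref{thmk3}. \qed

\begin{remark}
Theorem~\ref{thmk3} does not extend to finite quotients. A Ricci-flat Enriques
surface $N$ has $H_3(N;\Z_2)\neq0$, and minimizing area in the non-zero class
produces a smooth, closed, stable minimal hypersurface. By Theorem~\ref{thmk3},
its lift to the K3 double cover is unstable.
\end{remark}

\end{document}
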